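\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\HC{{\mathcal H}}
\def\G{{\mathcal G}}
\def\eps{\varepsilon}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\sech}{sech}
\numberwithin{equation}{section}

\begin{document}

\title[Systoles and minimal periods]{Systoles and minimal periods of
Riemann surfaces of large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare two invariants of a closed Riemann surface~$X$: its
hyperbolic systole, and the least squared length~$m(X)$ of a nonzero
period of its Jacobian.  P.~Buser and P.~Sarnak showed that the
largest value of each grows logarithmically in the genus~$g$.  We
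prove that the two extremal problems are asymptotically the same:
their optimal constants differ by a factor of exactly~$\pi$.  The key
tool is a sharp lower bound for the energy of an integral cohomology
class, obtained from the geodesic flow.  It gives
$\pi m(X)\sim\sys(X)$ whenever the systole is large and the first
eigenvalue is not extremely small.  It follows that every Jacobian
satisfies $m(X)\le(\frac2\pi+o(1))\log g$, and that almost all
principal congruence Hurwitz surfaces satisfy
$m(X)\ge\frac4{3\pi}\log g$.
\end{abstract}

\maketitle
\tableofcontents

\section{Period lattices and Riemann surfaces}

A closed Riemann surface of genus~$g\ge2$ determines both a hyperbolic
metric and a flat torus, its Jacobian.  Each has a shortest closed
geodesic, and one may ask how long that geodesic can be.  For the
hyperbolic metric this is a basic problem of systolic geometry;
see~\cite{Mur} for a survey.  For the torus it is a metric form of the
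Schottky problem, introduced by P.~Buser and P.~Sarnak~\cite{BS}.  We
begin with the definitions.

\begin{defn}
The {\em systole}~$\sys(X)$ of a closed Riemann surface~$X$ of genus
at least~$2$ is the length of a shortest closed geodesic of its
hyperbolic metric.
\end{defn}

\begin{defn}
The {\em energy} of a class~$a\in H^1(X;\Z)$ is
$E(a)=\int_X|\omega|^2$, where~$\omega$ is the harmonic form
representing~$a$.  The {\em minimal period} of~$X$ is
\[
m(X)=\min\{E(a) : 0\ne a\in H^1(X;\Z)\}.
\]
\end{defn}

By Poincar\'e duality,~$m(X)$ is the least squared length of a nonzero
vector in the period lattice of the principally polarized Jacobian.
It is also called the Buser--Sarnak invariant.

Let~$S(g)$ and~$M(g)$ be the suprema of~$\sys(X)$ and of~$m(X)$ over
surfaces of genus between~$2$ and~$g$, and set
\[
c_{\rm sys}=\limsup_{g\to\infty}\frac{S(g)}{\log g},\qquad
c_{\rm per}=\limsup_{g\to\infty}\frac{M(g)}{\log g}.
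\]
Using surfaces of genus exactly~$g$ gives the same two constants.

The area of an embedded disk yields~$S(g)\le2\log(4g-2)$.  Buser and
Sarnak found congruence covers with systole at least
$\frac43\log g-O(1)$, and M.~Katz, M.~Schaps and U.~Vishne~\cite{KSV}
obtained this bound over every totally real field.  Thus
\begin{equation}\label{known}
c_{\rm sys}\in\left[\tfrac43,2\right].
\end{equation}
S.~Makisumi~\cite{Ma} showed that~$\frac43$ is optimal along such
towers.  For lower bounds valid in each genus, see~\cite{KS2,LP,Cai}.

A principally polarized abelian variety of dimension~$g$ can have
minimal period of order~$g$.  The main theorem of~\cite{BS} is that
for Jacobians the maximum has order~$\log g$, with
\begin{equation}\label{knownper}
0<c_{\rm per}\le\tfrac3\pi.
\end{equation}
See~\cite{La} for the connection with Seshadri constants,
and~\cite{Mue} for the second successive minimum.

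\begin{rem}\label{neither}
On an individual surface, either invariant can be small while the
other is large.  Along a sequence of cyclic covers the systole does
not decrease, while the minimal period tends to zero.  Pinching a
separating geodesic sends the systole to zero, while the Jacobian
converges to a product of Jacobians.
\end{rem}

Nevertheless, the two extremal problems have the same answer.

\begin{thm}\label{main}
As~$g\to\infty$, we have
\[
(1-o(1))\,S(g/3)\le\pi M(g)\le S(g)+O\big((\log g)^{3/4}\big).
\]
In particular,
\[
c_{\rm sys}=\pi\,c_{\rm per}.
\]
\end{thm}

Combining this with~\eqref{known}, we improve both sides
of~\eqref{knownper}.

\begin{cor}\label{cor}
Every closed Riemann surface of genus~$g$ satisfies
\[
m(X)\le\tfrac2\pi\log g+O\big((\log g)^{3/4}\big),
\]
and~$c_{\rm per}\in\left[\frac4{3\pi},\frac2\pi\right]$.
\end{cor}

\begin{rem}
We do not determine the value of~$c_{\rm sys}$.  Theorem~\ref{main}
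turns that problem into an equivalent one about period matrices, in
which the hyperbolic metric no longer appears.  Thus the area bound
for the systole is asymptotically sharp if and only if the
constant~$\frac2\pi$ is.  In that case the upper bound
$(\log g)^2/(\pi g)$ of~\cite{KS1} for the systolic ratio of arbitrary
metrics is asymptotically sharp as well, which would settle the
question raised in~\cite[Section~1]{KSV}.
\end{rem}

Behind Theorem~\ref{main} lies a formula for individual surfaces.
Denote by~$\lambda_1$ the least positive eigenvalue of the hyperbolic
Laplacian.

\begin{thm}\label{formula}
For each~$\eps\in(0,\frac12)$ there is a constant~$C$ with the
following property.  If~$s=\sys(X)\ge C$ and
$\lambda_1\ge e^{-(1/2-\eps)s}$, then
\[
|\pi m(X)-s|\le
C\min\left\{\sqrt s,\ \big(1+\lambda_1^{-1}\big)\,s\,e^{-s/8}\right\}.
\]
\end{thm}

By Remark~\ref{neither}, the hypothesis on~$\lambda_1$ cannot be
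dropped.  We do not know whether surfaces of maximal systole satisfy
it.  To prove Theorem~\ref{main}, we therefore modify an arbitrary
surface of large systole by joining two copies of it along many necks.

For arithmetic surfaces no modification is needed.  Let~$\Gamma$ be
the cocompact Fuchsian group of norm one elements of an order in a
quaternion algebra over a totally real field.  For an ideal~$I$ of
large norm, let~$X_I=\Gamma(I)\backslash\HC^2$ be the principal
congruence surface of level~$I$, where~$\HC^2$ is the hyperbolic
plane.

\begin{thm}\label{special}
Writing~$g$ for the genus of~$X_I$, we have
\[
m(X_I)=\tfrac1\pi\sys(X_I)+O_\Gamma\big(g^{-1/6}\log g\big)
\ge\tfrac4{3\pi}\log g-O_\Gamma(1).
\]
All but finitely many principal congruence Hurwitz surfaces satisfy
\[
m(X_I)\ge\tfrac4{3\pi}\log g.
\]
\end{thm}

In Section~\ref{two}, we state the energy estimate which produces the
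factor~$\pi$.  It is proved in Section~\ref{three}.
Section~\ref{four} derives its hypothesis from a bound
on~$\lambda_1$.  Section~\ref{five} contains the construction with
necks, and Section~\ref{six} deals with short separating geodesics.
The main theorems are proved in Section~\ref{finish}, and arithmetic
surfaces are treated in Section~\ref{hur}.

\section{Energy estimate}\label{two}

Let~$X$ be a closed hyperbolic surface of systole~$s$.  The letter~$C$
denotes constants which may change from line to line.  They depend
only on the parameters~$A$,~$B$ or~$\eps$ of the statement at hand,
and so does the meaning of ``$s$ is large''.

For a map~$u$ to~$\R$ or to~$\R/\Z$, write~$E(u)=\int|du|^2$.  This
depends only on the conformal structure.  A map~$u\colon X\to\R/\Z$
determines a class~$a=[du]\in H^1(X;\Z)$, and~$E(a)$ is the least
energy of a map in that class.  Let~$\ell(a)$ be the least length of
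an integer~$1$-cycle Poincar\'e dual to~$a$.  Then~$\ell(a)\ge s$
for~$a\ne0$.

Upper bounds for the energy come from collars, as in~\cite{BS}.  Near
a simple closed geodesic~$\gamma$ of length~$\ell$, the metric is
$d\rho^2+\cosh^2\!\rho\,dt^2$.  For~$w>0$, put
\[
k(w)=\int_{-w}^w\sech\rho\,d\rho,\qquad\text{so that}\quad
\pi-4e^{-w}\le k(w)<\pi.
\]
Let~$\phi_w(\rho)$ equal~$0$ for~$\rho\le-w$ and~$1$ for~$\rho\ge w$,
with derivative $\sech\rho/k(w)$ in between.  If the collar
$|\rho|<w$ is embedded, then~$\phi_w$ defines a map~$X\to\R/\Z$ whose
class is dual to~$\gamma$, and
\begin{equation}\label{collar}
E(\phi_w)=\ell/k(w).
\end{equation}

\begin{lemma}\label{width}
If~$\ell\le\frac32s$, then~$\gamma$ has an embedded collar of
width~$s/8$.
\end{lemma}

\begin{proof}
If the maximal width is~$w$, some geodesic arc of length~$2w$
meets~$\gamma$ orthogonally at both ends.  Together with the shorter
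arc of~$\gamma$ between its endpoints, it forms a noncontractible
loop.  Hence~$2w+\ell/2\ge s$.
\end{proof}

We will show that one cannot do much better than~\eqref{collar},
provided that maps of small energy are nearly constant off a small
set.  For~$x\in\R/\Z$, let~$|x|$ be the distance from~$x$ to~$0$.

\begin{defn}\label{conc}
Let~$A\ge1$.  The surface~$X$ is {\em $A$-concentrated} if for every
Lipschitz map~$u\colon X\to\R/\Z$ with~$E(u)\le s$, there is
a point~$c\in\R/\Z$ such that the function
$h=\max\{|u-c|-1/s,\,0\}$ satisfies
\[
\int_X h^2\le As.
\]
\end{defn}

\begin{thm}\label{energy}
Suppose that~$X$ is~$A$-concentrated and~$s$ is large.  Then every
nonzero class~$a\in H^1(X;\Z)$ with~$E(a)\le s$ satisfies
\[
\pi E(a)\ge\ell(a)-C\sqrt s.
\]
Consequently~$\pi m(X)\ge s-C\sqrt s$.
\end{thm}

\section{Proof of energy estimate}\label{three}

Let~$\mu$ be the Liouville measure on the unit tangent bundle of~$X$,
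normalized as area times angle.  Fix~$T>0$.  For a unit vector~$v$,
let~$\sigma_v\colon[0,T]\to X$ be the geodesic segment with initial
velocity~$v$.

The proof compares two moments of the integral of a form
over~$\sigma_v$.  The second moment measures energy, and the first
measures length.  They are related by the inequality~$n^2\ge|n|$ for
integers~$n$.  The first lemma is a version of the familiar variance
computation for the homology class of a long geodesic;
cf.~\cite{PS}.

\begin{lemma}\label{var}
A harmonic~$1$-form~$\omega$ satisfies
\[
\int\Big(\int_{\sigma_v}\omega\Big)^2d\mu(v)
=8\pi\log\cosh(T/2)\int_X|\omega|^2\le4\pi T\int_X|\omega|^2.
\]
\end{lemma}

\begin{proof}
Lift to the unit disk so that a given point~$x$ is the origin, and
write~$\omega=\operatorname{Re}(f(z)\,dz)$ with~$f$ holomorphic.  Then
$|\omega(x)|^2=|f(0)|^2/4$.  The geodesic in the direction~$\theta$ is
$\sigma(t)=re^{i\theta}$ with~$r=\tanh(t/2)$, so that
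\[
\omega(\dot\sigma(t))=\tfrac12(1-r^2)
\operatorname{Re}\big(f(re^{i\theta})e^{i\theta}\big).
\]
By orthogonality of Fourier modes,
\[
\int_0^{2\pi}\omega(\dot\sigma(0))\,\omega(\dot\sigma(t))\,d\theta
=\pi|\omega(x)|^2\sech^2(t/2).
\]
Since the geodesic flow preserves~$\mu$, the integral in the statement
equals
\[
2\pi\int_X|\omega|^2\cdot\int_0^T(T-t)\sech^2(t/2)\,dt.
\]
The last factor is~$4\log\cosh(T/2)\le2T$.
\end{proof}

For a curve~$z$ of length~$|z|$, the Crofton formula states that
\begin{equation}\label{crofton}
\int\#(\sigma_v\cap z)\,d\mu(v)=4T|z|.
\end{equation}
We need a version for the algebraic intersection
number~$\sigma_v\cdot z$, so we must control cancellation.

Call two oriented geodesics of~$\HC^2$ {\em opposed} if they contain
positively oriented segments~$[p,q]$ and~$[q',p']$ respectively, each
of length~$3$, with~$d(p,p')\le1$ and~$d(q,q')\le1$.

\begin{lemma}\label{opp}
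If~$\alpha$ and~$\beta$ are not opposed, then the set of geodesics
crossing them with opposite signs has Liouville measure at most an
absolute constant.
\end{lemma}

\begin{proof}
Let~$J$ be the set of points at infinity lying to the left of~$\alpha$
and to the right of~$\beta$.  Define~$J'$ with the sides exchanged.
The geodesics in question join~$J$ to~$J'$.  If both sets are
nonempty, they are disjoint arcs, and each of the two closed
complementary arcs contains an endpoint of~$\alpha$ and an endpoint
of~$\beta$.

The measure of~$J\times J'$ is a multiple of the logarithm of a
cross-ratio.  If it is large enough, an isometry of the disk carries
the two complementary arcs into arbitrarily small neighborhoods of~$1$
and~$-1$.  Then~$\alpha$ and~$\beta$ are both close to the real
diameter.  They have~$J$ on different sides, so they are opposed.
\end{proof}

\begin{prop}\label{signed}
Let~$B\ge1$, let~$s$ be large, and let~$T=s/8$.  Let~$z$ be a union of
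smooth oriented closed curves, dual to a class~$a$, with~$|z|\le Bs$.
Then
\[
\int|\sigma_v\cdot z|\,d\mu(v)\ge4T\big(\ell(a)-C\big).
\]
\end{prop}

\begin{proof}
We first replace~$z$ by a sum of closed geodesics no two of whose
lifts are opposed.

A closed curve can be straightened to a closed geodesic, or to a
point, across a~$2$-chain whose area is at most its length.  Indeed,
projecting along perpendiculars in the annular cover sweeps out area
at most $\int|\sinh\rho|\,|dt|\le\int\cosh\rho\,|dt|$.  For a
contractible curve one cones in~$\HC^2$, with a similar estimate.  If
the curve is a geodesic polygon with~$j$ corners, the chain can
instead be made of at most~$2j$ geodesic triangles, so that its area
is at most~$2\pi j$.  Straightening does not increase length.

Straighten every component of~$z$.  Suppose that two lifts of the
resulting geodesics are opposed.  The segments~$[p,q]$ and~$[q',p']$
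correspond to disjoint arcs of the parametrizing circles.  Otherwise
the two lifts would differ by a deck transformation moving some point
by at most~$10<s$, so they would be the same oriented geodesic, which
is not opposed to itself.  Delete the two arcs, insert~$[p,p']$
and~$[q',q]$, and straighten again.  This lowers the length by at
least~$4$, and changes the cycle by the boundary of a chain of area at
most~$2\pi+8\pi$.

After at most~$Bs/4$ such steps we reach a cycle~$z'$ without opposed
lifts.  It satisfies~$\ell(a)\le|z'|\le Bs$, and~$z-z'$ bounds a chain
of area at most~$Cs$.  Let~$\nu$ be the integer valued multiplicity
function of that chain.  For almost all~$v$,
\[
|\sigma_v\cdot z-\sigma_v\cdot z'|
=|\nu(\sigma_v(T))-\nu(\sigma_v(0))|,
\]
and therefore
\begin{equation}\label{zz}
\int|\sigma_v\cdot z-\sigma_v\cdot z'|\,d\mu\le4\pi\int_X|\nu|\le CT.
\end{equation}

Each component of~$z'$ has length at least~$s$, so we can cut~$z'$
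into at most~$9B$ arcs of length at most~$s/8$.  Fix two of these arcs
and a lift of the first.  At most one lift of the second comes within
distance~$T$ of it, since two such lifts would produce a
noncontractible loop of length at most~$s/2$.  By Lemma~\ref{opp}, the
set of~$v$ for which~$\sigma_v$ crosses the two arcs with opposite
signs has measure at most~$CT$.  For the same reason~$\sigma_v$
crosses each arc at most once.

The difference~$\#(\sigma_v\cap z')-|\sigma_v\cdot z'|$ is at most
twice the number of pairs of crossings with opposite signs.  Summing
over pairs of arcs and using~\eqref{crofton}, we obtain
\[
\int|\sigma_v\cdot z'|\,d\mu\ge4T|z'|-CT.
\]
Together with~\eqref{zz}, this proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{energy}]
Let~$u\colon X\to\R/\Z$ be harmonic in the class~$a$, and
put~$E=E(a)\le s$.  Adding a constant, we may take~$c=0$ in
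Definition~\ref{conc}.  On the set where~$|u|\ge\frac38$ we
have~$h\ge\frac18$, so its area is at most~$64As$.  By the coarea
formula and the Cauchy--Schwarz inequality,
\[
\int_{3/8}^{1/2}|u^{-1}(\theta)|\,d\theta\le\sqrt{64As\cdot E}\le Cs.
\]
Choose a regular value~$\theta\in[\frac38,\frac12]$ whose level
set~$z$ has length at most~$Cs$.  Suitably oriented,~$z$ is dual
to~$a$.

Off~$z$, let~$\bar u\in(\theta-1,\theta)$ be the real representative
of~$u$.  Then $|\bar u|\le1/s+3h$.  This is clear if~$|\bar u|\le
\frac12$, and otherwise it follows from~$|\bar u|\le\frac58$ and
$|u|\ge\frac38$.  Take~$T=s/8$.  For almost all~$v$,
\[
\int_{\sigma_v}du=n(v)+\bar u(\sigma_v(T))-\bar u(\sigma_v(0)),
\]
where~$n(v)=\pm\,\sigma_v\cdot z$.  Since~$n(v)$ is an integer, it
follows that
\[
(1-2/s)\,|n(v)|\le\Big|\int_{\sigma_v}du\Big|
+3h(\sigma_v(0))+3h(\sigma_v(T)).
\]
Now take norms in~$L^2(\mu)$.  On the left, use~$n^2\ge|n|$ and
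Proposition~\ref{signed}.  On the right, use Lemma~\ref{var} and the
invariance of~$\mu$.  The result is
\[
(1-2/s)\sqrt{4T(\ell(a)-C)}\le\sqrt{4\pi TE}+6\sqrt{2\pi As}.
\]
Since~$4T=s/2$ and~$E\le s$, this gives
$\sqrt{\ell(a)-C}\le\sqrt{\pi E}+C$.  Squaring proves the first
assertion.  The second follows from it if~$m(X)\le s$, and is trivial
otherwise.
\end{proof}

\section{Small eigenvalues}\label{four}

A large systole forces sets of moderate area to expand, whatever the
value of~$\lambda_1$.  The following lemma uses the standard method of
averaging over an embedded ball; cf.~\cite{DW}.  Unlabeled norms
are~$L^2$ norms.

\begin{lemma}\label{small}
Let~$Y$ be a closed hyperbolic surface of large systole~$s$, and let
$0<\eps\le\frac14$.  Let~$P$ be the orthogonal projection onto the
span of the eigenfunctions with eigenvalue at most~$\eps(1-\eps)$.
\begin{enumerate}
\item Every~$f\in L^2(Y)$ satisfies
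$\|Pf\|_\infty^2\le e^{-(1/2-\eps)s}\|Pf\|^2$.
\item If a Lipschitz function~$f$ vanishes outside a set of area at
most $\frac12e^{(1/2-\eps)s}$, then~$\|f\|^2\le\frac4\eps E(f)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Averaging over circles of radius~$t$ multiplies an eigenfunction with
eigenvalue~$\delta(1-\delta)$, where~$0\le\delta\le\eps$, by
\[
\frac1{2\pi}\int_0^{2\pi}(\cosh t+\sinh t\cos\theta)^{-\delta}\,d\theta
\ge e^{-\eps t}.
\]
Hence~$Pf$ is obtained by averaging, over balls of radius~$s/2$, a
function of norm at most~$e^{\eps s/2}\|Pf\|$.  These balls are
embedded and have area at least~$e^{s/2}$.  The Cauchy--Schwarz
inequality gives~(1).

Under the hypothesis of~(2), part~(1) yields
\[
\|Pf\|^2\le\|f\|_1\|Pf\|_\infty\le2^{-1/2}\|f\|\,\|Pf\|.
\]
Thus~$\|f-Pf\|^2\ge\frac12\|f\|^2$, and
$E(f)\ge\frac12\eps(1-\eps)\|f\|^2$.
\end{proof}

\begin{lemma}\label{circle}
Suppose that a conformal metric on~$X$ satisfies
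$\min_{c}\|f-c\|^2\le\Lambda E(f)$ for all real Lipschitz
functions~$f$.  Then for each Lipschitz map~$u\colon X\to\R/\Z$ there
is a point~$c\in\R/\Z$ with
\[
\int_X|u-c|^2\le\pi^2\Lambda E(u).
\]
\end{lemma}

\begin{proof}
Let~$b$ be the mean of~$F=e^{2\pi iu}$, so that
$\|F-b\|^2\le4\pi^2\Lambda E(u)$.  Let~$e^{2\pi ic}$ be a point of the
unit circle nearest to~$b$.  Then
$4|u-c|\le|F-e^{2\pi ic}|\le2|F-b|$.
\end{proof}

\begin{cor}\label{gap}
If~$0<\eps<\frac12$,~$s$ is large and
$\lambda_1\ge e^{-(1/2-\eps)s}$, then~$X$ is~$(8/\eps)$-concentrated.
\end{cor}

\begin{proof}
Let~$E(u)\le s$, and choose~$c$ by Lemma~\ref{circle} with
$\Lambda=1/\lambda_1$.  The function~$h$ of Definition~\ref{conc}
vanishes outside a set of area at most
$\pi^2s^3/\lambda_1\le\frac12e^{(1/2-\eps/2)s}$.  Apply
Lemma~\ref{small}(2) with~$\eps/2$, noting that~$E(h)\le E(u)$.
\end{proof}

\section{Joining two surfaces by necks}\label{five}

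In this section we convert an arbitrary surface of large systole into
a concentrated one.

\begin{thm}\label{necks}
Let~$0<\eps<\frac1{10}$.  Let~$Y$ be a closed hyperbolic surface of
genus~$g$ whose systole~$s$ is large and at least~$\frac12\log g$.
Then there is a Riemann surface~$X$ of genus at most~$3g$ with
\[
\pi m(X)\ge(1-5\eps)s.
\]
\end{thm}

Put~$R=(\frac12-2\eps)s$, and let~$N\subset Y$ be a maximal set of
points at mutual distance at least~$R$.  The balls of radius~$R/2$
about these points are disjoint and embedded, so~$|N|\le g$.  For a
function~$f$ on~$Y$, let~$f_N\in\R^N$ be the vector of its averages
over the balls~$B(p,1)$, for~$p\in N$.

\begin{lemma}\label{cell}
Every~$f\in W^{1,2}(Y)$ satisfies
$\|f\|^2\le Ce^R\big(E(f)+|f_N|^2\big)$.
\end{lemma}

\begin{proof}
The Voronoi cell of~$p\in N$ is star-shaped, contains~$B(p,R/2)$, and
lies in the closed ball of radius~$R<s/2$.  In polar coordinates
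at~$p$, the Cauchy--Schwarz inequality gives, for~$r,r'\ge b\ge1$,
\begin{equation}\label{ray}
|f(r,\theta)-f(r',\theta)|^2\le Ce^{-b}
\Big|\int_{r'}^r|\partial_tf(t,\theta)|^2\sinh t\,dt\Big|,
\end{equation}
because~$\int_b^\infty dt/\sinh t\le Ce^{-b}$.  Take~$r'=b=1$ and
integrate over the part of the cell outside~$B(p,1)$.  The integrals
of~$f^2$ over~$B(p,1)$ and over its boundary are at most
$C\int_{B(p,1)}|df|^2+Cf_N(p)^2$, by the Poincar\'e and trace
inequalities.  Summing over~$p$ proves the lemma.
\end{proof}

We will match the points of~$N$ by a random permutation, using the
following inequality of L.~Mackey, M.~Jordan, R.~Chen, B.~Farrell and
J.~Tropp \cite[Corollary~10.3]{MJ}.  Let~$(A_{pq})$ be an~$n\times n$
array of Hermitian~$d\times d$ matrices, with~$\sum A_{pq}=0$ and
$\|A_{pq}\|\le b$ in operator norm.  Put
$\varsigma^2=\frac1n\|\sum A_{pq}^2\|$.  Then a uniformly random
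permutation~$\tau$ satisfies, for~$t\ge0$,
\begin{equation}\label{bern}
{\mathbb P}\Big(\lambda_{\max}\Big(\sum_pA_{p\,\tau(p)}\Big)\ge t\Big)
\le d\exp\Big(\frac{-t^2}{12\varsigma^2+4\sqrt2\,bt}\Big).
\end{equation}

\begin{prop}\label{match}
There is a permutation~$\tau$ of~$N$ with the following property.
If~$f,f'\in W^{1,2}(Y)$ satisfy~$f_N=f'_N\circ\tau$, then for some
constant~$c$,
\[
\|f-c\|^2+\|f'-c\|^2\le Cs^2e^R\big(E(f)+E(f')\big).
\]
\end{prop}

\begin{proof}
Consider the quadratic form~$Q(v)=\min\{E(f):f_N=v\}$ on~$\R^N$.
Let~$V$ be the span of its eigenvectors with eigenvalue at
most~$s^{-2}$.  It contains the constant vectors.  Let~$V_0$ be their
orthogonal complement in~$V$.

We claim that a unit vector~$v\in V$ has small coordinates.  Choose~$f$
with~$f_N=v$ and~$E(f)\le s^{-2}$.  Then~$\|f\|^2\le Ce^R$ by
Lemma~\ref{cell}, so~$\|Pf\|_\infty^2\le Ce^{-\eps s}$ by
Lemma~\ref{small}(1).  Moreover~$\|f-Pf\|^2\le CE(f)$.  Averaging
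over~$B(p,1)$, we find that~$v(p)^2\le\eta$ for all~$p$,
where~$\eta=Cs^{-2}$.

Let~$x_p\in V_0$ be the orthogonal projection of the~$p$-th standard
basis vector.  Then~$\sum x_p=0$ and~$|x_p|^2\le\eta$, and
$\sum x_px_p^T$ is the identity of~$V_0$.  Apply~\eqref{bern} to the
operators
\[
A_{pq}=\begin{pmatrix}0&x_px_q^T\\ x_qx_p^T&0\end{pmatrix}
\]
on~$V_0\oplus V_0$.  Here~$b=\eta$ and
$\varsigma^2=\dim V_0/|N|\le\eta$.  For~$t=\frac12$, the right side
of~\eqref{bern} is at most~$2g\exp(-1/(60\eta))$.  This is less
than~$1$, since~$\log g\le2s$.  Hence some~$\tau$ satisfies
\[
|\langle v_0,v_0'\circ\tau\rangle|\le\tfrac12|v_0|\,|v_0'|
\qquad\text{for all }v_0,v_0'\in V_0.
\]
Write two vectors of~$V$ as~$v=c+v_0$ and~$v'=c'+v_0'$, with~$c,c'$
constant and~$v_0,v_0'\in V_0$.  Then
\begin{equation}\label{angle}
\begin{aligned}
|v-v'\circ\tau|^2&\ge|N|(c-c')^2+\tfrac12\big(|v_0|^2+|v_0'|^2\big)\\
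&\ge\tfrac12\big(|v-c|^2+|v'-c|^2\big).
\end{aligned}
\end{equation}

Now let~$f,f'$ be as in the statement, and put~$E=E(f)+E(f')$.
Let~$v,v'$ be the projections of~$f_N,f'_N$ to~$V$.  By the definition
of~$V$,
\[
|f_N-v|^2+|f'_N-v'|^2\le s^2E.
\]
Hence~$|v-v'\circ\tau|^2\le2s^2E$.  By~\eqref{angle}, we obtain
$|f_N-c|^2+|f'_N-c|^2\le Cs^2E$.  Finally, apply Lemma~\ref{cell}
to~$f-c$ and~$f'-c$.
\end{proof}

Define~$r_0$ by~$2\pi\sinh r_0=s$, so that~$r_0=\log s+O(1)$.  Remove
from~$Y$ the open disks~$B(p,r_0)$, for~$p\in N$, and take two copies
of what remains.  Glue the circle about~$p$ in the first copy to the
circle about~$\tau(p)$ in the second, by an orientation reversing
isometry.  We call these circles {\em seams}.  The result is a closed
connected Riemann surface~$X$ of genus~$2g+|N|-1\le3g$, with a
continuous conformal metric~$\G$.  Let~$\G_{\rm hyp}$ be its
hyperbolic metric, and let~$s'=\sys(X)$.

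\begin{lemma}\label{compare}
We have~$\G\le\G_{\rm hyp}\le C\G$ and~$2R-4r_0\le s'\le Cs$.
\end{lemma}

\begin{proof}
Near a seam, use the conformal coordinates~$(x,\theta)$, where
$|x|=\int_{r_0}^rdt/\sinh t$ and the sign of~$x$ records the copy.
With~$x_0=\log\coth(r_0/2)$, we have
\[
\G=\frac{dx^2+d\theta^2}{\sinh^2(x_0-|x|)}.
\]
This is the maximum of two metrics of curvature~$-1$.  Ahlfors's form
of the Schwarz lemma~\cite{Ah} gives~$\G\le\G_{\rm hyp}$.

A point at distance more than~$1$ from the seams is the center of an
embedded hyperbolic disk of radius~$1$.  Any other point is the center
of an embedded coordinate disk of Euclidean radius~$1/(Cs)$, and the
length density of~$\G$ at that point is at least~$s/2\pi$.  In both
cases, the Schwarz lemma gives~$\G_{\rm hyp}\le C\G$.  Since the seams
are noncontractible,~$s'\le Cs$.

Suppose that some noncontractible loop has~$\G$-length less than
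$2R-4r_0$, which is less than~$s$.  We may take it to be simple.  If
it meets a seam, it stays in the annulus formed by the regions
$r_0\le r<R-r_0$ on the two sides of that seam.  It winds around this
annulus, so its length is at least~$2\pi\sinh r_0=s$.  If it meets no
seam, it bounds a disk in a copy of~$Y$.  This disk must contain a
removed disk, so again the length is at least~$s$.  Both cases are
contradictory.
\end{proof}

In the next two lemmas, norms and areas are taken with respect
to~$\G$.

\begin{lemma}\label{poin}
Every real Lipschitz function~$F$ on~$X$ satisfies
\[
\min_c\|F-c\|^2\le Cs^3e^RE(F).
\]
\end{lemma}

\begin{proof}
Restrict~$F$ to the two copies and extend harmonically over the
removed disks, obtaining~$f,f'\in W^{1,2}(Y)$.  By the mean value
property, both~$f_N(p)$ and~$f'_N(\tau(p))$ equal the mean of~$F$ over
the corresponding seam.

The annulus~$r_0<r<r_0+1$ is conformally a flat cylinder of
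circumference~$2\pi$ and height~$x_1\ge1/(Cs)$.  Consider the~$j$-th
Fourier mode of the boundary values on the seam, where~$j\ne0$.  The
least energy of an extension to this cylinder is~$\tanh(|j|x_1)$ times
the energy of the harmonic extension to the disk.  Hence
$E(f)+E(f')\le CsE(F)$, and Proposition~\ref{match} applies.
\end{proof}

\begin{lemma}\label{smallX}
If a Lipschitz function~$h$ on~$X$ vanishes outside a set of area at
most~$\frac12e^{(1/2-\eps)s}$, then~$\|h\|^2\le CE(h)$.
\end{lemma}

\begin{proof}
Let~$K$ be the union of the regions~$r_0\le r\le r_0+1$ in both
copies.  Let~$\chi$ be the minimum of~$1$ and the distance to the
seams.  On each copy,~$\chi h$ extends by zero to~$Y$, so
Lemma~\ref{small}(2) gives
\[
\|h\|^2\le\|\chi h\|^2+\int_Kh^2\le CE(h)+C\int_Kh^2.
\]
Apply~\eqref{ray} with~$b=r_0$,~$r\in[r_0,r_0+1]$ and
$r'\in[R/2-1,R/2]$, and integrate.  Since the balls~$B(p,R/2)$ are
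disjoint, we get
\[
\int_Kh^2\le CE(h)+Ce^{r_0-R/2}\|h\|^2.
\]
For large~$s$, the last term can be absorbed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{necks}]
Let~$u\colon X\to\R/\Z$ have energy at most~$s'\le Cs$.  By
Lemmas~\ref{poin} and~\ref{circle}, there is a point~$c$ for which
$h=\max\{|u-c|-1/s',\,0\}$ vanishes outside a set of~$\G$-area at most
\[
Cs^6e^R\le\tfrac12e^{(1/2-\eps)s}.
\]
By Lemmas~\ref{smallX} and~\ref{compare}, the hyperbolic integral
of~$h^2$ is at most~$Cs'$.  Thus~$X$ is~$C$-concentrated, and
Theorem~\ref{energy} yields
\[
\pi m(X)\ge s'-C\sqrt{s'}\ge(1-4\eps)s-C\sqrt s\ge(1-5\eps)s.
\qedhere
\]
\end{proof}

\section{Separating geodesics}\label{six}

We turn to the upper bound.  Short separating geodesics contribute no
periods, and they can make the collars of other geodesics narrow.  We
avoid them by passing to an innermost piece of the surface.

We use two known facts.  The first is the collar lemma
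\cite[Theorem~4.1.1]{Bu}: a simple closed geodesic of length~$b$ has
an embedded collar of width~$d_0$, where~$\sinh d_0\sinh(b/2)=1$, and
disjoint simple closed geodesics have disjoint collars.  Note
that~$d_0\ge e^{-b/2}$.  The second is a theorem of
H.~Parlier~\cite{Pa}: in each genus, the supremum of the length of the
shortest nonseparating closed geodesic equals the maximal systole.

\begin{prop}\label{upper}
There is an absolute constant~$C$ such that every surface~$X$ of
genus~$g$ satisfies, for all~$r\ge1$,
\[
m(X)\le\frac{S(g)+2r}{\pi-4e^{-r}}+Cre^{2r}.
\]
\end{prop}

\begin{proof}
Put~$w_0=e^{-2r}$.  If a nonseparating simple closed geodesic has
length at most~$4r$, then~\eqref{collar} with~$w=w_0$ gives
$m(X)\le Cre^{2r}$.  Assume from now on that there is no such
geodesic.

Among the subsurfaces of~$X$ bounded by a single simple closed
geodesic of length at most~$4r$, let~$Z$ have least genus, and
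let~$\beta$ be its boundary.  Its genus is at most~$g/2$.  If there is
no such subsurface, put~$Z=X$.  In both cases, every simple closed
geodesic in the interior of~$Z$ is longer than~$4r$.

Let~$\gamma$ be a shortest loop in~$Z$ which is nonzero in
$H_1(Z;\Z/2)$, and let~$\ell$ be its length.  It is a nonseparating
simple closed geodesic in the interior of~$Z$.  It is also
isometrically embedded in~$Z$: a shortcut would split it into two
shorter loops, one of which is nonzero in homology.

We claim that
\begin{equation}\label{ell}
\ell\le S(g)+2r.
\end{equation}
If~$Z=X$, this is Parlier's theorem.  Otherwise, apply that theorem to
the double of~$Z$, which has genus at most~$g$.  We obtain a loop of
length at most~$S(g)$ which is nonzero in homology modulo~$2$.  If it
crosses~$\beta$, cut it into arcs along~$\beta$, and close each arc by
an arc of~$\beta$ of length at most~$2r$.  Since~$\beta$ is
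null-homologous, one of the resulting loops is nonzero in homology.
It lies in a copy of~$Z$, proving~\eqref{ell}.

Call a point~$x\in\gamma$ {\em bad} if it lies within distance~$r$
of~$\beta$, or if it lies on a noncontractible loop in~$Z$ of length
at most~$4r$.  There are no bad points if~$Z=X$.  Otherwise, let~$b$
be the length of~$\beta$, and let~$d_0\ge w_0$ be the width of its
collar.  This collar is disjoint from~$\gamma$.

If~$x$ is bad for the second reason, the shortest noncontractible loop
at~$x$ is simple, hence freely homotopic to~$\beta$.  Its length~$l$
satisfies
\[
\sinh(l/2)=\sinh(b/2)\cosh d=\cosh d/\sinh d_0,
\]
where~$d\ge d_0$ is the length of a perpendicular from~$x$ to~$\beta$.
It follows that~$l>1$ and~$d\le d_0+2r$.  Thus every bad point, of
either kind, lies within~$2r$ of the boundary curve of the collar
of~$\beta$ in~$Z$.  That curve has length~$b\coth(b/2)\le4r+2$.  So
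any two bad points are within~$7r$ of each other, and all bad points
lie in a subarc of~$\gamma$ of length at most~$14r$.

In normal coordinates~$(t,\rho)$ along~$\gamma$, consider the region
\[
\Omega=\{|\rho|<w_0\}\cup\{|\rho|<r,\ \gamma(t)\text{ not bad}\}.
\]
It maps into~$Z$, and we claim that it is embedded.  Suppose that two
distinct points $(t,\rho)$ and~$(t',\rho')$ have the same image.  The
two normal segments form a path from~$\gamma(t)$ to~$\gamma(t')$.
Close it up by the shorter arc of~$\gamma$, which is no longer than
this path.  We get a noncontractible loop of length at most
$2(|\rho|+|\rho'|)<4r$.  Hence both~$\gamma(t)$ and~$\gamma(t')$ are
bad.  But then the loop has length less than~$4w_0<1$, which we have
excluded.

Let~$\chi(t)$ be the minimum of~$1$ and the distance along~$\gamma$ to
the set of bad points.  On~$\Omega$, put
\[
u=\chi(t)\,\phi_r(\rho)+(1-\chi(t))\,\phi_{w_0}(\rho).
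\]
This function is an integer on the boundary of~$\Omega$.  Extending it
by zero, we obtain a map~$X\to\R/\Z$ whose class is dual to~$\gamma$,
and is therefore nonzero.  The part where~$\chi=1$ has energy at
most~$\ell/k(r)$.  The remaining values of~$t$ have measure at
most~$14r+2$, and contribute at most~$C/w_0$ per unit length.  The
proposition now follows from~\eqref{ell}.
\end{proof}

\section{Proof of the main theorems}\label{finish}

\begin{proof}[Proof of Theorem~\ref{main} and Corollary~\ref{cor}]
In Proposition~\ref{upper}, take $e^r=(\log g)^{1/3}$.  Since~$S$ is
nondecreasing and~$S(g)\le2\log(4g-2)$, we obtain the upper bound
for~$M(g)$.

In the congruence tower of levels~$2^j$ over a fixed arithmetic
surface, consecutive genera have bounded ratio.  Hence the bound
of~\cite{BS,KSV} gives~$S(g)\ge\frac43\log g-O(1)$ for all~$g$.  For
large~$g$, we may therefore apply Theorem~\ref{necks} to a surface of
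genus at most~$g/3$ and systole~$S(g/3)$.  This yields
$\pi M(g)\ge(1-5\eps)S(g/3)$, where~$\eps$ is arbitrarily small.

Dividing both bounds by~$\log g$ gives~$c_{\rm sys}=\pi c_{\rm per}$.
The corollary follows from the area bound and~\eqref{known}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{formula}]
By Corollary~\ref{gap}, the surface~$X$ is~$(8/\eps)$-concentrated.

First we show that a geodesic of length~$s$ is nonseparating.
Otherwise~$\frac12\phi_1$ extends to a map~$X\to\R/\Z$ of energy less
than~$s$.  By Lemma~\ref{width}, this map takes each of the values~$0$
and~$\frac12$ on a set of area at least $s(\sinh(s/8)-\sinh1)$.  For
large~$s$ this contradicts concentration.  Now~\eqref{collar} gives
\[
\pi m(X)\le s+Cse^{-s/8}.
\]
Together with Theorem~\ref{energy}, this proves the bound~$C\sqrt s$.

Let~$a$ be a class with~$E(a)=m(X)$.  By Theorem~\ref{energy}, we have
$\ell=\ell(a)\le s+C\sqrt s\le\frac32s$.  A shortest cycle dual to~$a$
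is therefore a single closed geodesic~$\gamma$.  It is simple, since
otherwise it would split into two noncontractible loops.  By
Lemma~\ref{width}, it has a collar of width~$w=s/8$.

Let~$\chi(\rho)$ equal~$1$ for~$|\rho|\le w-1$, vanish
for~$|\rho|\ge w$, and be linear in between.  Put
$\omega_0=\kappa\,\chi(\rho)\sech\rho\,d\rho$, with the
constant~$\kappa$ chosen so that~$\omega_0$ has integral~$1$ across
the collar.  This closed form represents~$\pm a$.  The
Cauchy--Schwarz inequality on each normal segment gives
$\|\omega_0\|^2\ge\ell/\pi$.  Moreover
$|d^*\omega_0|=\kappa|\chi'(\rho)|\sech\rho$, so that
$\|d^*\omega_0\|^2\le Cse^{-w}$.

Write the harmonic representative as~$\omega_0-df$, where~$f$ has mean
zero.  Then
\[
\|df\|^2=\langle d^*\omega_0,f\rangle
\le\lambda_1^{-1/2}\|d^*\omega_0\|\,\|df\|.
\]
Consequently
\[
m(X)=\|\omega_0\|^2-\|df\|^2\ge s/\pi-C\lambda_1^{-1}se^{-s/8},
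\]
which completes the proof.
\end{proof}

\section{The periods of Hurwitz surfaces}\label{hur}

We now specialize to the congruence surfaces~$X_I$.  By the
Jacquet--Langlands correspondence~\cite{JL} and the bound of
S.~Gelbart and H.~Jacquet~\cite{GJ}, they satisfy
$\lambda_1(X_I)\ge\frac3{16}$.  The trace estimate of~\cite{KSV} gives
\begin{equation}\label{ksv}
\sys(X_I)\ge\tfrac43\log g-c(\Gamma).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{special}]
Theorem~\ref{formula} applies to~$X_I$ when~$g$ is large.
By~\eqref{ksv} and the area bound, its error term is
$O(se^{-s/8})=O(g^{-1/6}\log g)$.  This proves the first assertion.

For the principal congruence subgroups of the~$(2,3,7)$ triangle
group, it is shown in~\cite[Section~7]{KSV} that
\[
\sys(X_I)>2\log\Big(\Big(\frac{21(g-1)}{16}\Big)^{2/3}-3\Big).
\]
Therefore
\[
m(X_I)\ge\frac4{3\pi}\Big(\log g+\log\frac{21}{16}\Big)-o(1),
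\]
and this exceeds~$\frac4{3\pi}\log g$ for all but finitely many~$I$.
\end{proof}

\begin{thebibliography}{MJCFT}

\bibitem[Ah]{Ah} L.~Ahlfors, {\em An extension of Schwarz's lemma},
Trans. Amer. Math. Soc. 43 (1938), 359--364.

\bibitem[Bu]{Bu} P.~Buser, {\em Geometry and spectra of compact
Riemann surfaces}, Progress in Mathematics 106, Birkh\"auser, 1992.

\bibitem[BS]{BS} P.~Buser and P.~Sarnak, {\em On the period matrix of
a Riemann surface of large genus}, with an appendix by J.~H.~Conway
and N.~J.~A.~Sloane, Invent. Math. 117 (1994), 27--56.

\bibitem[Cai]{Cai} Y.~Cai, {\em A note on surfaces with large
systoles}, arXiv:2608.26660.

\bibitem[DW]{DW} D.~DeGeorge and N.~Wallach, {\em Limit formulas for
multiplicities in $L^2(\Gamma\backslash G)$}, Ann. of Math. 107
(1978), 133--150.

\bibitem[GJ]{GJ} S.~Gelbart and H.~Jacquet, {\em A relation between
automorphic representations of ${\rm GL}(2)$ and ${\rm GL}(3)$}, Ann.
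Sci. \'Ecole Norm. Sup. 11 (1978), 471--542.

\bibitem[JL]{JL} H.~Jacquet and R.~Langlands, {\em Automorphic forms
on ${\rm GL}(2)$}, Lecture Notes in Mathematics 114, Springer, 1970.

\bibitem[KS1]{KS1} M.~Katz and S.~Sabourau, {\em Entropy of
systolically extremal surfaces and asymptotic bounds}, Ergodic Theory
Dynam. Systems 25 (2005), 1209--1220.

\bibitem[KS2]{KS2} M.~Katz and S.~Sabourau, {\em Logarithmic systolic
growth for hyperbolic surfaces in every genus}, Proc. Amer. Math. Soc.
(2025).

\bibitem[KSV]{KSV} M.~Katz, M.~Schaps and U.~Vishne, {\em Logarithmic
growth of systole of arithmetic Riemann surfaces along congruence
subgroups}, J. Differential Geom. 76 (2007), 399--422.

\bibitem[La]{La} R.~Lazarsfeld, {\em Lengths of periods and Seshadri
constants of abelian varieties}, Math. Res. Lett. 3 (1996), 439--447.

\bibitem[LP]{LP} M.~Liu and B.~Petri, {\em Random surfaces with large
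systoles}, arXiv:2312.11428.

\bibitem[MJCFT]{MJ} L.~Mackey, M.~Jordan, R.~Chen, B.~Farrell and
J.~Tropp, {\em Matrix concentration inequalities via the method of
exchangeable pairs}, Ann. Probab. 42 (2014), 906--945.

\bibitem[Ma]{Ma} S.~Makisumi, {\em A note on Riemann surfaces of large
systole}, J. Ramanujan Math. Soc. 28 (2013), 359--377.

\bibitem[Mue]{Mue} B.~Muetzel, {\em On the second successive minimum
of the Jacobian of a Riemann surface}, Geom. Dedicata 161 (2012),
85--107.

\bibitem[Mur]{Mur} P.~Murillo, {\em On systole, kissing number and
volume of arithmetic manifolds}, arXiv:2509.00857.

\bibitem[Pa]{Pa} H.~Parlier, {\em The homology systole of hyperbolic
Riemann surfaces}, Geom. Dedicata 157 (2012), 331--338.

\bibitem[PS]{PS} R.~Phillips and P.~Sarnak, {\em Geodesics in homology
classes}, Duke Math. J. 55 (1987), 287--297.

\end{thebibliography}

\end{document}
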